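\documentclass[12pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newenvironment{definition}[1][Definition]{\begin{trivlist}
\item[\hskip \labelsep {\bfseries #1}]}{\end{trivlist}}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\MP}{(\operatorname{MP})^{\varrho,\theta}_{f}}

\begin{document}

\title{The Stochastic Heat Flow and Symbiotic Branching:\\
A Well-posed Martingale Problem in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the critical 2d stochastic heat flow is the unique solution of an explicit martingale problem, among measure-valued processes that give polynomially small mass to small balls. The same problem is well-posed for symbiotic branching with any positive correlation, which constructs this model in the plane. For negative correlation the noise has to vanish.
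\end{abstract}

\begin{center}
1. I{\footnotesize NTRODUCTION}
\end{center}

This note establishes a dichotomy between triviality and well-posedness for a family of SPDE which are critical in two space dimensions. The family is
\begin{equation}\label{spde}
\partial_t X^i=\tfrac12\Delta X^i+\sqrt{\gamma X^1X^2}\,\dot W^i,\qquad i=1,2,
\end{equation}
where $\dot W^1,\dot W^2$ are space-time white noises with correlation $\varrho\in[-1,1]$. It was introduced in \cite{EF} under the name symbiotic branching. For $\varrho=0$ it is the mutually catalytic model of \cite{DP}, and for $\varrho=1$ and $X^1=X^2$ it is the multiplicative stochastic heat equation. On the line the solutions are functions. In the plane the product $X^1X^2$ has no obvious meaning, and two cases have been constructed. For $\varrho=0$ and small $\gamma$ the product can be read as a collision local time \cite{DEFMPX,DFMPX}. For $\varrho=1$ one has to send $\gamma$ to zero logarithmically as the noise is regularised. Following the moment computations in \cite{BC,GQT}, Caravenna, Sun and Zygouras \cite{CSZ} obtained in this way a family of measure-valued limits indexed by $\theta\in\RR$, the critical 2d stochastic heat flow.

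It has been an open problem to characterise this flow by an evolution equation. Tsai \cite{Tsai} characterised it by axioms, which presuppose a two-parameter linear flow with independent increments and prescribe its first four moments. Nakashima \cite{Nak} proved that it solves the heat equation driven by a martingale measure, and expressed the covariation measure $\Lambda$ as a limit of rescaled squares of the solution. That description is the same for all $\theta$, so it cannot determine the law. Chen \cite{Chen} derived an exact equation for $\Lambda$ in which $\theta$ does appear. To our knowledge, uniqueness has not been proved for any martingale problem of the flow, and no planar version of \eqref{spde} with continuous paths has been constructed for $0<\varrho<1$.

\smallskip
Theorem \ref{main} below settles both questions. With $P_\eps$ the heat semigroup and $c_E$ Euler's constant, we replace the formal relation $\Lambda=\gamma X^1X^2$ by
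\begin{equation*}
P_\eps X^1\,P_\eps X^2=\frac{\varrho}{4\pi}\Big(\log\frac1\eps-c_E-\theta\Big)\Lambda+o(1),
\end{equation*}
understood after integration in space and time. This is a pathwise form of the boundary condition which defines a point interaction in the plane \cite{AGHH}. For $\varrho\in(0,1]$ the resulting martingale problem has exactly one solution in law. No linearity, independence, Markov property or finite moments are assumed of a solution. We do require a weak Frostman bound, item 2 of the Definition below, and we do not know whether it can be dropped.

Uniqueness is proved by duality, a method also used by Konarovskyi, Lehmann and von Renesse \cite{KLR} for the Dean-Kawasaki equation. One takes an arbitrary solution of the martingale problem and computes its Laplace functional by running a dual evolution backwards in the exponent. In \cite{KLR} the dual is a deterministic Cole-Hopf solution. Here it is a second copy of the process, as in the self-duality of Mytnik \cite{Myt} and its extension in \cite{EF}. The two It\^o corrections which ought to cancel are then both infinite. We compare them over short time steps, where their conditional expectations agree exactly, and control the remainder as in Lindeberg's method. Lindeberg arguments of other kinds were applied to the stochastic heat flow in \cite{CSZ,Tsai}. Our third moment bound adapts the resolvent estimates of \cite{DFT,DR,GQT}.

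\begin{center}
2. S{\footnotesize TATEMENT AND PROOF OF THE MAIN RESULT}
\end{center}

Let $p_r$ and $P_r$ be the kernel and the semigroup of $\frac12\Delta$ on $\RR^2$, so that $p_r^2=(4\pi r)^{-1}p_{r/2}$. We write $\|\cdot\|_q$ for norms in space and $\|\cdot\|_{L^q}$ for norms with respect to $\PP$. For a pair $\mu=(\mu^1,\mu^2)$ of finite measures and $\eta\in(0,1)$, put
\begin{equation*}
|\mu|=\mu^1+\mu^2,\qquad Q_r\mu=P_r\mu^1\,P_r\mu^2,\qquad [\mu]_\eta=\langle|\mu|,1\rangle+\sup_{0<r\le1}r^{1-\eta}\big\|P_r|\mu|\big\|_\infty .
\end{equation*}
Finiteness of $[\mu]_\eta$ means that balls of radius $r$ have mass $O(r^{2\eta})$. Clearly
\begin{equation}\label{basic}
\|Q_r\mu\|_1\le\big\|P_r|\mu|\big\|_2^2\le[\mu]_\eta^2\,r^{\eta-1},\qquad 0<r\le1 .
\end{equation}
Initial data are taken from the set $\mathcal I$ of pairs $f=(f^1,f^2)$ of nonnegative continuous functions with compact support, where $f^1=f^2$ is required if $\varrho=1$. Filtrations satisfy the usual conditions.

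A function-valued solution of \eqref{spde} would satisfy item 1 below with $\Lambda(dt,dx)=\gamma X^1_t(x)X^2_t(x)\,dt\,dx$. We first leave $\Lambda$ unspecified, and then tie it to $X$ through the regularised products
\begin{equation*}
C^\eps_t(\phi)=\int_0^t\langle Q_\eps X_s,\phi\rangle\,ds .
\end{equation*}

\begin{definition}
Let $\varrho\in[-1,1]$ and $f\in\mathcal I$. Let $X$ be an adapted, weakly continuous process of pairs of finite measures with $X_0=f$. Let $\Lambda$ be a random measure on $[0,\infty)\times\RR^2$ such that $\Lambda_t(\phi)=\int_0^t\!\int\phi\,d\Lambda$ is finite, adapted and continuous for bounded $\phi$. We call $(X,\Lambda)$ a \emph{$\varrho$-system} if
\begin{enumerate}
\item for $\phi\in C_b^2$ the processes
\begin{equation*}
M^i_t(\phi)=\langle X^i_t,\phi\rangle-\langle f^i,\phi\rangle-\frac12\int_0^t\langle X^i_s,\Delta\phi\rangle\,ds
\end{equation*}
are local martingales with $\langle M^i(\phi),M^i(\phi')\rangle_t=\Lambda_t(\phi\phi')$ and $\langle M^1(\phi),M^2(\phi')\rangle_t=\varrho\Lambda_t(\phi\phi')$,
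\item for some $\eta\in(0,1)$, almost surely $\sup_{t\le T}[X_t]_\eta<\infty$ for every $T$.
\end{enumerate}
For $\theta\in\RR$, a $\varrho$-system solves the martingale problem $\MP$ if moreover
\begin{enumerate}
\item[3.] for all $t\geq0$ and $\phi\in C_b^2$, in probability as $\eps\to0$,
\begin{equation*}
C^\eps_t(\phi)-\frac{\varrho}{4\pi}\Big(\log\frac1\eps-c_E-\theta\Big)\Lambda_t(\phi)\to0 .
\end{equation*}
\end{enumerate}
\end{definition}

If $\varrho=1$, then $M^1=M^2$ and hence $X^1=X^2$.

Solutions will come from the lattice $\ZZ_N=N^{-1/2}\ZZ^2$. We equip it with the measure $dx$ which gives weight $1/N$ to each site, and with the Laplacian $\Delta_N\phi(x)=N\sum_{y\sim x}(\phi(y)-\phi(x))$. Let $p^N_r$ be the transition density of $\frac12\Delta_N$. For $\varrho>0$ and large $N$ consider
\begin{equation}\label{lattice}
dX^i_t(x)=\tfrac12\Delta_NX^i_t(x)\,dt+\sqrt{N\gamma_NX^1_t(x)X^2_t(x)}\,dB^i_t(x),\qquad X_0=f,
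\end{equation}
where the pairs $(B^1(x),B^2(x))$ are independent $\varrho$-correlated Brownian motions, and
\begin{equation*}
\frac1{\varrho\gamma_N}=\int_0^\infty e^{-r}p^N_{2r}(0)\,dr-\frac\theta{4\pi}.
\end{equation*}
Thus $\gamma_N\sim4\pi/(\varrho\log N)$. Nonnegative weak solutions of \eqref{lattice} exist by \cite{EF}.

\begin{thm}\label{main}
Let $f\in\mathcal I$.
\begin{enumerate}
\item[(a)] For $\varrho\in(0,1]$ and $\theta\in\RR$, the problem $\MP$ has a solution, which is unique in law. It is a Markov process, it is random if $f^1,f^2\not\equiv0$, and it is the limit in law of \eqref{lattice} as $N\to\infty$.
\item[(b)] For $\varrho=1$, the solution is the critical 2d stochastic heat flow with parameter $\theta$ started from $f^1$, in the normalisation of \cite{GQT,Tsai}.
\item[(c)] For $\varrho<0$, every $\varrho$-system is trivial, that is, $\Lambda=0$ and $X_t=P_tf$. For $\varrho>0$, suppose that a $\varrho$-system has $\PP(\Lambda_t(1)>0)>0$ and that $\gamma_\eps C^\eps_t(1)\to\Lambda_t(1)$ in probability for some numbers $\gamma_\eps$. Then $\gamma_\eps\log(1/\eps)\to4\pi/\varrho$.
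\end{enumerate}
\end{thm}

We prove existence first, then a duality, and finally deduce the theorem. One identity is used throughout. As usual, the $M^i$ extend to martingale measures, and $s\mapsto\langle X^i_s,P_{t-s}\phi\rangle$ is a stochastic integral of $P_{t-s}\phi$ (cf.\ \cite[Section II.5]{Per}). Apply It\^o's formula to $P_rX^1_t(x)P_rX^2_t(x)$ and integrate against $\phi$, using the stochastic Fubini theorem. This gives
\begin{equation}\label{ito}
d\langle Q_rX_t,\phi\rangle=\partial_r\langle Q_rX_t,\phi\rangle\,dt+\varrho\,d\Lambda_t(p_r^2*\phi)+dR^r_t ,
\end{equation}
where
\begin{equation*}
R^r_t=\int_0^t\!\!\int P_r(\phi\,P_rX^2_s)\,dM^1+\int_0^t\!\!\int P_r(\phi\,P_rX^1_s)\,dM^2 .
\end{equation*}
The integrands are bounded by $\|\phi\|_\infty[X_s]_\eta\,r^{\eta-1}$ for $r\le1$. Integrating over $r\in[\eps',\eps]\subset(0,1]$, we obtain
\begin{equation}\label{scales}
C^\eps_t(\phi)-C^{\eps'}_t(\phi)+\varrho\,\Lambda_t\Big(\int_{\eps'}^\eps p_r^2*\phi\,dr\Big)=D_t-D_0-R_t ,
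\end{equation}
where $D_t=\int_{\eps'}^\eps\langle Q_rX_t,\phi\rangle dr$, the process $R$ is a local martingale, and
\begin{equation}\label{small}
|D_t|\le C\eps^\eta[X_t]_\eta^2,\qquad \langle R\rangle_t\le C\eps^{2\eta}\Lambda_t(1)\sup_{s\le t}[X_s]_\eta^2 .
\end{equation}
Moreover $|p_r^2*\phi-p_{2r}(0)\phi|\le C$ for $\phi\in C_b^2$, since $p_r$ is even, is bounded by $C/r$ and has variance $2r$.

All this remains true for \eqref{lattice}, with constants independent of $N$. There $\Lambda=\gamma_NX^1X^2\,dt\,dx$, the objects $p_r,P_r,Q_r,[\,\cdot\,]_\eta$ are those of the lattice, and $\eps'=0$ is allowed. We use this reading in the proofs of the next two lemmas. Since $p^N_{2r}(0)\le C/r$ and $p^N_{2r}(0)\to1/(4\pi r)$, dominated convergence yields, as $N\to\infty$,
\begin{equation}\label{window}
\begin{aligned}
\frac1{\varrho\gamma_N}-\int_0^\infty e^{-\lambda r}p^N_{2r}(0)\,dr&\to\frac{\log\lambda-\theta}{4\pi},\\
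\frac1{\varrho\gamma_N}-\int_0^\eps p^N_{2r}(0)\,dr&\to\frac1{4\pi}\Big(\log\frac1\eps-c_E-\theta\Big).
\end{aligned}
\end{equation}

\begin{lem}\label{third}
Let $\varrho\in(0,1]$, $\kappa\in(0,1)$ and $T>0$. There is $C$ such that, for all large $N$, the solutions of \eqref{lattice} satisfy
\begin{equation}\label{mom}
\EE\big(P_r|X_t|(x)\big)^3\le Cr^{-\kappa}\qquad\text{for all }x,\ t\le T,\ 0<r\le1 .
\end{equation}
\end{lem}

\begin{proof}
For fixed $N$ the total mass has all moments, because its quadratic variation grows at most at a rate proportional to its square. Hence
\[m_t(x,x',y)=\EE\big[X^1_t(x)X^2_t(x')|X_t|(y)\big]\]
is bounded, locally uniformly in $t$. By It\^o's formula $\partial_tm\le(\mathcal A+\mathcal V)m$. Here $\mathcal A$ is the generator of three independent walks and, with $\chi=N\ind_{\{0\}}$,
\begin{equation*}
\mathcal Vm=\gamma_N\big[\varrho\,\chi(x-x')m(x,x,y)+2\chi(x-y)m(x,x,x')+2\chi(x'-y)m(x',x',x)\big].
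\end{equation*}
The semigroup $e^{t(\mathcal A+\mathcal V)}$ on $\ell^\infty$ preserves positivity, and $e^{t(\mathcal A+\mathcal V)}1$ increases with $t$. Therefore, for $t\le T$ and $\lambda\geq1$,
\begin{equation*}
m_t\le Ce^{\lambda T}\int_0^\infty\lambda e^{-\lambda s}e^{s(\mathcal A+\mathcal V)}1\,ds=Ce^{\lambda T}\sup_n\bar m_n,\qquad \bar m_n=\sum_{j=0}^n\big((\lambda-\mathcal A)^{-1}\mathcal V\big)^j1 .
\end{equation*}

Let $-e(k)$ be the symbol of $\frac12\Delta_N$, so that $e(k)\geq c|k|^2$ on the torus $[-\pi\sqrt N,\pi\sqrt N]^2$. Put $E(k,l)=\lambda+e(k)+e(l)+e(k+l)$. By induction, $\gamma_N\bar m_n(x,x,y)=\int e^{ik\cdot(y-x)}\nu_n(dk)$ for an increasing sequence of finite positive measures, given by $\nu_0=\gamma_N\delta_0$ and
\begin{equation*}
\frac{\nu_{n+1}(dk)}{\gamma_N}=\delta_0(dk)+\frac{\varrho\,\nu_n(dk)}{(2\pi)^2}\int\frac{dl}{E(k,l)}+\frac{4\,dk}{(2\pi)^2}\int\frac{\nu_n(dl)}{E(k,l)} .
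\end{equation*}
Write $1/E=\int_0^\infty e^{-rE}dr$. The Cauchy-Schwarz inequality then bounds $(2\pi)^{-2}\int dl/E(k,l)$ by $\int_0^\infty e^{-\lambda r}p_{2r}(0)dr$. For $w(k)=(\lambda+e(k))^{-\kappa}$ we also have
\begin{equation*}
\frac4{(2\pi)^2}\int\frac{w(k)\,dk}{E(k,l)}\le\int_{\RR^2}\frac{(c|k|^2)^{-\kappa}\,dk}{c|k|^2+\lambda+e(l)}=C_\kappa w(l),
\end{equation*}
with $C_\kappa$ independent of $\lambda$ and $N$. Integrate the recursion against $w$, and use $\nu_n\le\nu_{n+1}$ and \eqref{window}:
\begin{equation*}
\Big(\frac{\varrho(\log\lambda-\theta)}{4\pi}-C_\kappa-o(1)\Big)\int w\,d\nu_n\le1 ,
\end{equation*}
where $o(1)$ refers to $N\to\infty$ and is uniform in $n$. We fix $\lambda$ so large that $\int w\,d\nu_n\le1$ for all $n$ and all large $N$.

For $u\le T+1$ we have $e^{-ue(k)}\le Cu^{-\kappa}w(k)$. Hence, for $s\le T$,
\begin{equation*}
\gamma_N\iint p_u(x-y)^2p_u(x-y')\,m_s(y,y,y')\,dy\,dy'\le Cp_{2u}(0)\sup_n\int e^{-ue(k)}\nu_n(dk)\le Cu^{-1-\kappa}.
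\end{equation*}
It\^o's formula for the cube of the martingale $P_{t+r-s}|X_s|(x)$, $s\le t$, now bounds the left side of \eqref{mom} by $C+C\int_r^{t+r}u^{-1-\kappa}du$.
\end{proof}

\begin{lem}\label{exist}
Let $\varrho\in(0,1]$. The laws of the lattice pairs $(X,\Lambda)$ are tight. Every limit point solves $\MP$, satisfies \eqref{mom} for all $\kappa\in(0,1)$ and $T>0$, and has
\begin{equation}\label{reg}
\EE\sup_{t\le T}[X_t]_{1/6}^{5/2}<\infty .
\end{equation}
\end{lem}

\begin{proof}
We take $\kappa=1/20$ and first prove \eqref{reg} uniformly in $N$. Since $f$ has compact support, $\EE P_r|X_t|(x)=P_{r+t}|f|(x)\le Ce^{-|x|}$ for bounded $t$ and $r\le1$. H\"older's inequality and \eqref{mom} give
\begin{equation}\label{fivehalf}
\EE\big(P_r|X_t|(x)\big)^{5/2}\le Cr^{-\kappa}e^{-|x|/4}.
\end{equation}
Taking $r=1$, the inequalities of Minkowski and Doob bound the supremum of the total mass in $L^{5/2}$. Next, on each interval $jr\le s\le(j+1)r$ the process $P_{(j+2)r-s}|X_s|(x)$ is a martingale, and
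\begin{equation*}
\big\|P_{3r}|X_s|\big\|_\infty\le Cr^{-2/5}\big\|P_{(j+2)r-s}|X_s|\big\|_{5/2}.
\end{equation*}
Apply Doob's inequality for each $x$, integrate \eqref{fivehalf} over $x$ and sum over $j$. This gives
\[\EE\sup_{s\le T}\big\|P_{3r}|X_s|\big\|_\infty^{5/2}\le Cr^{-2-\kappa}.\]
We multiply by $r^{25/12}$ and sum over dyadic $r$. As $\|P_r|X_s|\|_\infty$ decreases in $r$, this proves \eqref{reg}.

For an interval $I=[a,a+h]$ with $h\le1$, let
\begin{equation*}
\tau^x_I=\int_I\int p_{a+2h-s}(x-y)^2\,\Lambda(ds,dy).
\end{equation*}
This is the quadratic variation over $I$ of the martingale $P_{a+2h-s}X^1_s(x)$. By the Burkholder-Davis-Gundy inequality,
\begin{equation}\label{bdg}
\|\tau^x_I\|_{L^{q/2}}\le C\,\big\|P_h|X_{a+h}|(x)\big\|_{L^q}^2,\qquad q\in\{5/2,3\}.
\end{equation}
For $h\geq1/N$ we have $\Lambda(I\times\RR^2)\le Ch\int\tau^x_I\,dx$. Thus \eqref{fivehalf} gives $\EE\,\Lambda(I\times\RR^2)^{5/4}\le Ch^{5/4-\kappa}$. Summing over a partition of $[0,T]$ into such intervals shows that the increasing processes $\Lambda_t(1)$ are tight in $C[0,T]$.

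The factor $e^{-|x|/4}$ in \eqref{fivehalf} shows that neither $\Lambda$ nor $X$ loses mass at spatial infinity. Each $\langle X^i,\phi\rangle$ is the sum of a continuous martingale with tight bracket and a drift with tight Lipschitz constant. Hence $(X,\Lambda)$ is tight in the space of continuous measure-valued paths, and item 1 passes to the limit (cf.\ \cite[Chapters VI and IX]{JS}). So do \eqref{mom} and \eqref{reg}, by the local limit theorem and Fatou's lemma.

It remains to check item 3. On the lattice $C^0_t=\Lambda_t/\gamma_N$, so \eqref{scales} with $\eps'=0$ reads
\begin{equation*}
C^\eps_t(\phi)-\varrho\Big(\frac1{\varrho\gamma_N}-\int_0^\eps p_{2r}(0)\,dr\Big)\Lambda_t(\phi)=D_t-D_0-R_t+O(\eps)\Lambda_t(1).
\end{equation*}
By \eqref{small} and \eqref{reg}, the right side tends to zero in probability as $\eps\to0$, uniformly in large $N$. For fixed $\eps$, by \eqref{window}, the left side converges in law along the subsequence to the expression in item 3.
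\end{proof}

We return to the continuum. In preparation for the duality, we show that item 3 determines the conditional expectation of $\Lambda$. Let
\begin{equation}\label{G}
G(u)=\int_0^\infty\frac{e^{\theta v}u^{v-1}}{\Gamma(v)}\,dv,\qquad\text{so that}\qquad\int_0^\infty e^{-\lambda u}G(u)\,du=\frac1{\log\lambda-\theta}\quad(\lambda>e^\theta).
\end{equation}
In particular $G$ is locally integrable. For $\varrho>0$ and a function $\psi$ of time and space, put
\begin{equation*}
U_t(\psi)=\frac{4\pi}\varrho\int_0^\infty\!\!\int_0^\infty G(u)\,\big\langle Q_rX_t,\,P_{u/2}\psi(t+r+u,\cdot)\big\rangle\,dr\,du .
\end{equation*}
We localise with the stopping times
\begin{equation*}
\sigma_M=M\wedge\inf\{t:\ [X_t]_\eta+\Lambda_t(1)>M\},
\end{equation*}
which tend to infinity with $M$. We always take $M>[f]_\eta$. Since $[X_t]_\eta$ is lower semicontinuous in $t$, we have $[X_t]_\eta+\Lambda_t(1)\le M$ on all of $[0,\sigma_M]$. Part (ii) of the next lemma is an identity of the kind found for the stochastic heat flow in \cite{Chen}.

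\begin{lem}\label{potential}
\begin{enumerate}
\item[(i)] For every $\varrho$-system and $\phi\in C_b^2$, the process $C^\eps_t(\phi)-\frac{\varrho}{4\pi}\log(1/\eps)\Lambda_t(\phi)$ converges in probability as $\eps\to0$, locally uniformly in $t$.
\item[(ii)] Let $\varrho>0$ and let $(X,\Lambda)$ solve $\MP$. Then for all $M$, all $a\geq0$ and all Borel $\psi\geq0$, with $\sigma=\sigma_M$,
\begin{equation}\label{P}
\EE\Big[\int_a^{\sigma}\!\!\int\psi\,d\Lambda+U_\sigma(\psi)\,\Big|\,\FF_a\Big]=U_a(\psi)\qquad\text{on }\{\sigma>a\}.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{scales}, \eqref{small} and $|p_r^2*\phi-\phi/(4\pi r)|\le C$, the processes in (i) form a Cauchy family.

For (ii), let $e_\xi(x)=e^{i\xi\cdot x}$, $\lambda>e^\theta$ and $\lambda'=\lambda+|\xi|^2/4$. Set
\[V^\eps_t=\int_\eps^\infty e^{-\lambda(t+r)}\langle Q_rX_t,e_\xi\rangle\,dr .\]
From \eqref{ito} and an integration by parts in $r$,
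\begin{equation*}
dV^\eps_t=-e^{-\lambda(t+\eps)}\,dC^\eps_t(e_\xi)+\frac\varrho{4\pi}\Big(\int_\eps^\infty e^{-\lambda'r}\frac{dr}r\Big)e^{-\lambda t}\,d\Lambda_t(e_\xi)+d\tilde R^\eps_t ,
\end{equation*}
where $\tilde R^\eps$ is a local martingale. The integral in brackets equals $\log(1/\eps)-c_E-\log\lambda'+o(1)$. On $[0,\sigma]$, the bounds \eqref{small} show that $V^\eps\to V^0$ uniformly and that $\tilde R^\eps$ converges in $L^2$ to a martingale. By (i), the convergence in item 3 is locally uniform in $t$, so it may be integrated against $e^{-\lambda t}$. We conclude that
\begin{equation*}
V^0_t+\frac\varrho{4\pi}(\log\lambda'-\theta)\int_0^te^{-\lambda s}\,d\Lambda_s(e_\xi),
\end{equation*}
stopped at $\sigma$, is a martingale. In view of \eqref{G}, this is \eqref{P} for $\psi(s,x)=e^{-\lambda s}e_\xi(x)$. Integrated over an $\FF_a$-measurable subset of $\{\sigma>a\}$, both sides of \eqref{P} are positive measures acting on $\psi$. They have the same Fourier-Laplace transform, so they agree.
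\end{proof}

The duality function is that of \cite{EF}, up to a constant factor. Put $\beta=\sqrt{(1+\varrho)/(1-\varrho)}$ for $\varrho<1$ and $\beta=0$ for $\varrho=1$. For pairs $\mu,\nu$, one of which has bounded densities, let
\begin{equation*}
\mu\diamond\nu=-\langle\mu^1+\mu^2,\nu^1+\nu^2\rangle+i\beta\,\langle\mu^1-\mu^2,\nu^1-\nu^2\rangle .
\end{equation*}
This expression is symmetric and has nonpositive real part. The martingale measures $M^1\pm M^2$ are orthogonal, with covariation measures $2(1\pm\varrho)\Lambda$. Hence, for bounded $\nu$ (with $\nu^1=\nu^2$ if $\varrho=1$), the process $s\mapsto X_s\diamond P_{t-s}\nu$ is a complex local martingale with bilinear bracket
\begin{equation}\label{bracket}
8(1+\varrho)\int_0^s\!\!\int Q_{t-u}\nu(y)\,\Lambda(du,dy).
\end{equation}

\begin{thm}\label{duality}
Let $\varrho\in(0,1]$, and let $X$ be a $\varrho$-system which satisfies \eqref{P}. Let $Y$ be an independent solution, started from $g\in\mathcal I$, as constructed in Lemma \ref{exist}. Then for $0\le a<b$ and every bounded $\FF_a$-measurable $\zeta$,
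\begin{equation}\label{dual}
\EE\big[\zeta\,e^{X_b\diamond g}\big]=\lim_{\eps\to0}\EE\big[\zeta\,e^{X_a\diamond P_\eps Y_{b-a}}\big].
\end{equation}
\end{thm}

\begin{proof}
Assume $|\zeta|\le1$. Let $\eta$ be the exponent of $X$ in item 2, fix $M$, and put $\sigma=\sigma_M$ and $\kappa=\eta/8$. Let $s_j=a+jh$ with $h=(b-a)/n$, and suppose $h,\eps\le1/2$. Constants may depend on $M$, but not on $h$, $j$ or $\eps$. We switch off the noise at time $\sigma$ by setting $\hat X_t=P_{t-t\wedge\sigma}X_{t\wedge\sigma}$. This process satisfies item 1 with the restriction $\hat\Lambda$ of $\Lambda$ to $[0,\sigma]$.

We collect some estimates. Since $f$ is bounded and integrable, \eqref{P} at time $0$ gives $\EE\hat\Lambda(ds\times\RR^2)\le C\,ds$ on $[0,b]$. By It\^o's formula, for $s\le b$ and $r\le1$,
\begin{equation}\label{L2}
\EE\big\|P_r|\hat X_s|\big\|_2^2\le C+C\int_0^s\frac{du}{r+u}\le Cr^{-\kappa}.
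\end{equation}
Let $w_j(s)=(s_{j+1}-s)^{-\kappa}$ on $[s_j,s_{j+1})$ and $w_j=0$ elsewhere. From \eqref{basic} and $\int_0^vr^{\eta-1}(v-r)^{-\kappa}dr=Cv^{\eta-\kappa}$ we get
\begin{equation}\label{Uw}
U_s(w_j)\le Ch^{\eta-\kappa}\qquad\text{for }s_j\le s\le\sigma ,
\end{equation}
and $U_s(w_j)=0$ for $s\geq s_{j+1}$. For $Y$, the bound \eqref{mom} gives
\begin{equation}\label{Y}
\big\|(P_r|Y_t|(x))^2\big\|_{L^{3/2}}\le Cr^{-\kappa}\qquad(t\le b,\ r\le1).
\end{equation}
Moreover $Y$ satisfies \eqref{P}, by Lemma \ref{potential}. If $\psi$ is bounded and vanishes after a fixed time, then \eqref{basic} and \eqref{reg} allow us to let $M\to\infty$ there. Thus for $Y$ the identity \eqref{P} holds with $\sigma=\infty$ and without the term $U_\sigma$.

We interpolate between the two sides of \eqref{dual} by
\begin{equation*}
H_j=\EE\big[\zeta\,\ind_{\{\sigma>s_j\}}\exp\big(X_{s_j}\diamond P_\eps Y_{b-s_j}\big)\big],\qquad 0\le j\le n .
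\end{equation*}
Fix $j<n$ and work on $\Omega_j=\{\sigma>s_j\}$. Put $\mu=X_{s_j}$, $\nu=Y_{b-s_{j+1}}$ and
\begin{equation*}
W=\mu\diamond P_{h+\eps}\nu,\qquad Z=\hat X_{s_{j+1}}\diamond P_\eps\nu-W,\qquad \tilde Z=P_\eps\mu\diamond Y_{b-s_j}-W .
\end{equation*}
Then
\[H_j=\EE[\zeta e^{W+\tilde Z};\Omega_j],\qquad \big|H_{j+1}-\EE[\zeta e^{W+Z};\Omega_j]\big|\le\PP(s_j<\sigma\le s_{j+1}).\]
As $W$ and $W+Z$ lie in the closed left half-plane,
\begin{equation}\label{taylor}
\big|e^{W+Z}-e^W(1+Z+Z^2/2)\big|\le|Z|^3 ,
\end{equation}
and likewise for $\tilde Z$. Let $\mathcal G$ be generated by $\FF_{s_j}$ and the history of $Y$ up to time $b-s_{j+1}$. Given $\mathcal G$, both $Z$ and $\tilde Z$ are martingale increments, so the linear terms have conditional mean zero.

For the quadratic terms, let
\begin{equation*}
K(\mu,\nu)=\frac{4\pi}\varrho\iint_{r+u<h}G(u)\,\big\langle Q_r\mu,\,P_{u/2}Q_{h-r-u}\nu\big\rangle\,dr\,du .
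\end{equation*}
The essential point is that $K(\mu,\nu)=K(\nu,\mu)$. With $\psi_j(s,\cdot)=\ind_{[s_j,s_{j+1})}(s)\,Q_{\eps+s_{j+1}-s}\nu$, the formulas \eqref{bracket} and \eqref{P} give
\begin{align*}
\EE[Z^2\mid\mathcal G]&=8(1+\varrho)\big(K(\mu,P_\eps\nu)-\EE[U_\sigma(\psi_j)\mid\mathcal G]\big),\\
\EE[\tilde Z^2\mid\mathcal G]&=8(1+\varrho)\,K(P_\eps\mu,\nu).
\end{align*}
Averaging over $Y$ first, \eqref{Y} and \eqref{Uw} yield
\[\EE[U_\sigma(\psi_j);\Omega_j]\le Ch^{\eta-\kappa}\,\PP(s_j<\sigma<s_{j+1}).\]
The integrands defining $K(\mu,P_\eps\nu)$ and $K(P_\eps\mu,\nu)$ converge pathwise to that of $K(\mu,\nu)$ as $\eps\to0$. By \eqref{basic} and \eqref{Y}, their $L^{3/2}$-norms on $\Omega_j$ are at most $CG(u)r^{\eta-1}(h-r-u)^{-\kappa}$, which is integrable in $(r,u)$. Hence both terms converge to $K(\mu,\nu)$ in $L^1(\Omega_j)$, and
\begin{equation}\label{second}
\limsup_{\eps\to0}\sum_j\EE\Big[\big|\EE[Z^2-\tilde Z^2\mid\mathcal G]\big|;\Omega_j\Big]\le Ch^{\eta-\kappa}.
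\end{equation}

We turn to the remainders in \eqref{taylor}. Let $A=\iint w_j\,d\hat\Lambda$. Apply the Burkholder-Davis-Gundy inequality, and then Minkowski's inequality conditionally on $(X,\Lambda)$ together with \eqref{Y}. This gives $\EE[|Z|^3;\Omega_j]\le C\,\EE A^{3/2}$. Now $A$ is the final value of a continuous increasing process $A_s$. By \eqref{P} and \eqref{Uw}, it satisfies $\EE[A-A_s\mid\FF_s]\le Ch^{\eta-\kappa}$ for all $s\geq s_j$. As in Khasminskii's lemma,
\begin{equation*}
\EE A^2=2\,\EE\int(A-A_s)\,dA_s\le Ch^{\eta-\kappa}\,\EE A .
\end{equation*}
Since $\EE A\le Ch^{1-\kappa}$, the Cauchy-Schwarz inequality gives
\begin{equation}\label{remX}
\EE[|Z|^3;\Omega_j]\le Ch^{(\eta-\kappa)/2}\,h^{1-\kappa}.
\end{equation}

The real and imaginary parts of $\tilde Z$ have quadratic variation at most $C\iint(P_{r+\eps}|\mu|)^2\,d\Lambda^Y$. Here $\Lambda^Y$ is the covariation measure of $Y$, and $r\in(0,h)$ is the time remaining until $b-s_j$. Let $I$ be the time interval on which $r\in[v,2v]$, where $v=2^{-l}h$ and $l\geq1$. On $I$ we have $p_r\le2p_{2v}$, so by Jensen's inequality
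\begin{equation*}
(P_{r+\eps}|\mu|)^2\le4P_{v/2}\big[(P_{3v/2+\eps}|\mu|)^2\big].
\end{equation*}
Also $p_{v/2}\le Cv\,p_u^2$ for $u\in[v,2v]$. The contribution of $I$ is therefore at most
\[Cv\int\big(P_{3v/2+\eps}|\mu|(x)\big)^2\,\tau^x_I\,dx ,\]
with $\tau^x_I$ formed from $\Lambda^Y$. By \eqref{reg} the processes behind \eqref{bdg} are true martingales for $Y$, so \eqref{bdg} applies. Together with \eqref{Y} and Minkowski's inequality it gives
\begin{equation*}
\EE[|\tilde Z|^3\mid\FF_{s_j}]\le CB^{3/2},\qquad B=\sum_{l\geq1}(2^{-l}h)^{1-\kappa}\big\|P_{2^{-l}h}|\mu|\big\|_2^2 .
\end{equation*}
On $\Omega_j$ we have $B\le Ch^{\eta-\kappa}$ by \eqref{basic}, and $\EE[B;\Omega_j]\le Ch^{1-2\kappa}$ by \eqref{L2}. Thus
\begin{equation}\label{remY}
\EE[|\tilde Z|^3;\Omega_j]\le Ch^{(\eta-\kappa)/2}\,h^{1-2\kappa}.
\end{equation}

Summing \eqref{remX} and \eqref{remY} over $j$ and using \eqref{second}, we arrive at
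\begin{equation*}
\limsup_{\eps\to0}|H_n-H_0|\le\PP(\sigma\le b)+Ch^{3\eta/16}.
\end{equation*}
Removing the indicators from $H_0$ and $H_n$ costs at most $2\PP(\sigma\le b)$, and $P_\eps g\to g$ uniformly. We let $h\to0$ and then $M\to\infty$ to obtain \eqref{dual}.
\end{proof}

The right side of \eqref{dual} has the form $\lim_\eps\EE[\zeta\,\Phi_\eps(X_a)]$, where the bounded functions $\Phi_\eps$ do not depend on the solution $X$. This is what yields uniqueness.

\begin{proof}[Proof of Theorem \ref{main}]
(a) Existence is Lemma \ref{exist}. The functions $\mu\mapsto e^{\mu\diamond g}$, $g\in\mathcal I$, are closed under products and complex conjugation. They generate the Borel $\sigma$-field on pairs of finite measures (on equal pairs if $\varrho=1$), so they form a determining class.

Let $X$ be any $\varrho$-system started from $f$ which satisfies \eqref{P}. By Lemma \ref{potential} this includes all solutions of $\MP$. Given $t_1<\dots<t_{k+1}$, apply \eqref{dual} with $a=t_k$, $b=t_{k+1}$ and $\zeta$ a function of $(X_{t_1},\dots,X_{t_k})$. It shows that the law of this vector determines the law of $(X_{t_1},\dots,X_{t_{k+1}})$. By induction, starting from $t_1=0$, all such $X$ have the same law. The measure $\Lambda$ is determined by $X$ through item 1.

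In particular the lattice systems have only one limit point. By \eqref{dual}, $\EE[e^{X_b\diamond g}\mid\FF_a]$ is a weak $L^2$-limit of functions of $X_a$, which gives the Markov property. Finally, we have seen that the solution satisfies $\EE\iint\psi\,d\Lambda=U_0(\psi)$. This is positive for $\psi=\ind_{[0,t]}$ if $f^1,f^2\not\equiv0$, so the solution is then random.

(b) Let $\mathcal Z$ be the stochastic heat flow started from $f^1$. We use three known facts about it.
\begin{itemize}
\item It is a continuous process of finite measures, and $(\mathcal Z,\mathcal Z)$ satisfies item 1 with $\varrho=1$ and square-integrable martingales \cite{Nak}.
\item It satisfies \eqref{mom} for every $\kappa>0$ \cite{LZ}. The bound there is polylogarithmic and is stated for the Lebesgue initial datum. A multiple of that datum dominates $f^1$, and the moments for it increase with $t$.
\item The conditional covariance of $\langle\mathcal Z_t,\phi\rangle$ and $\langle\mathcal Z_t,\phi'\rangle$ given $\FF_a$ is $U_a(\psi)$, where $\psi(s,\cdot)=\ind_{\{s\le t\}}P_{t-s}\phi\,P_{t-s}\phi'$. This is the second moment formula of \cite{BC,GQT}, combined with the flow property and the independence of increments \cite{Tsai}.
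\end{itemize}
The proof of \eqref{reg} used only \eqref{mom}, the compact support of $f$ and the martingale property. So $(\mathcal Z,\mathcal Z)$ is a $1$-system. By item 1, the conditional covariance above also equals $\EE[\int_a^\infty\!\int\psi\,d\Lambda\mid\FF_a]$. The choices $\phi=e_\xi$ and $\phi'=1$, with $\xi$ and $t$ varying, determine a measure on time and space. Hence
\[\EE\Big[\int_a^\infty\!\!\int\psi\,d\Lambda\,\Big|\,\FF_a\Big]=U_a(\psi)\qquad\text{for all }\psi\geq0 .\]
For $\psi=e^{-\lambda s}e_\xi$ the martingale $U_t(\psi)+\int_0^t\!\int\psi\,d\Lambda$ is continuous, by item 2. Optional stopping gives \eqref{P} for these $\psi$, and then for all $\psi\geq0$ as in Lemma \ref{potential}. By the proof of (a), $(\mathcal Z,\mathcal Z)$ has the law of the solution of $(\operatorname{MP})^{1,\theta}_f$.

(c) By Lemma \ref{potential}(i), every $\varrho$-system satisfies
\begin{equation*}
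\frac{C^\eps_t(1)}{\log(1/\eps)}\to\frac{\varrho}{4\pi}\Lambda_t(1)\qquad\text{in probability.}
\end{equation*}
The left side is nonnegative. For $\varrho<0$ this forces $\Lambda=0$, and item 1 reduces to the heat equation. For $\varrho>0$, the claim follows by comparing this limit with $\gamma_\eps C^\eps_t(1)\to\Lambda_t(1)$ on the event $\{\Lambda_t(1)>0\}$.
\end{proof}

\end{document}
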